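\documentclass{amsart}
\usepackage{times,amsmath,amssymb}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}
\newtheorem{example}[thm]{Example}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\F}{\mathcal F}
\newcommand{\K}{\mathcal K}
\newcommand{\N}{\mathcal N}
\newcommand{\re}{\operatorname{Re}}
\newcommand{\im}{\operatorname{Im}}

\begin{document}
\title[Coercive forms for elliptic operators]{Existence and nonexistence of coercive forms for elliptic operators in $\R^n$}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass{35J30, 35J40, 11E25, 12D15}

\begin{abstract}
Outside Hilbert's cases, elliptic operators with real constant coefficients are constructed that have no coercive integro-differential form on any bounded $C^1$ domain, even with measurable coefficients. Elliptic sums of squares of every order are shown to have coercive forms on all such domains. The operators that have a constant coefficient coercive form on each bounded Lipschitz domain are characterized algebraically.
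\end{abstract}
\maketitle

\section{Introduction}

Let $f\in\R[\zeta_1,\ldots,\zeta_n]$, $n\geq2$, be homogeneous of degree $2d\geq 2$ and \emph{positive definite} ($pd$). By an \emph{elliptic operator} will be meant an operator $L=f(D)$, $D=-i\partial$, with such a symbol. Integration by parts attaches many forms to $L$, each with its own Neumann problem.

\begin{defn}
A \emph{form for $L$} on an open set $\Omega\subset\R^n$ is an expression
\[
a[u,v]=\sum_{|\alpha|,|\beta|\leq d}\int_\Omega a_{\alpha\beta}\,\partial^\alpha u\,\overline{\partial^\beta v}\,dx,\qquad a_{\alpha\beta}\in L^\infty(\Omega;\C),
\]
such that $a[u,v]=\int Lu\,\overline v$ for $u,v\in C_c^\infty(\Omega)$. It is \emph{coercive} if there are $c>0$ and $C$ with
\begin{equation}\label{coercive}
\re a[u,u]\geq c\|u\|_{H^d(\Omega)}^2-C\|u\|_{L^2(\Omega)}^2\qquad\mbox{for all }u\in C_c^\infty(\R^n).
\end{equation}
It is \emph{semibounded} if \eqref{coercive} holds with $c=0$.
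\end{defn}

No boundary condition is imposed in \eqref{coercive}. This is the estimate on which the variational theory of the Neumann problem rests.
\begin{equation}\label{question}
\mbox{\textit{Which elliptic operators have a coercive form, and on which domains?}}
\end{equation}

For example, on a bounded Lipschitz domain:\smallskip

\noindent(i) The bi-Laplacian has the form $\int|\Delta u|^2$, which is not coercive, and the form $\int|\nabla^2u|^2$, which is.\smallskip

\noindent(ii) Suppose $f$ is interior to the closed cone $\Sigma_{n,2d}$ of \emph{sums of squares} ($sos$). Then $f=\epsilon|\zeta|^{2d}+\sum p_j^2$, and $\int\epsilon|\nabla^du|^2+\sum|p_j(D)u|^2$ is coercive.\smallskip

\noindent(iii) In \emph{Hilbert's cases} \cite{Hil88}, namely $n=2$, $d=1$ and $(n,2d)=(3,4)$, every nonnegative $f$ is an $sos$. Hence (ii) applies to every elliptic operator \cite{Ver07}.\smallskip

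Whether a \emph{given} form is coercive is a classical matter. By the theorem of N.~Aronszajn and K.~T. Smith \cite{Aro54}, \cite{Smi61}, $\sum\int|p_j(D)u|^2$ is coercive exactly when the $p_j$ have no common nontrivial complex zero. S.~Agmon \cite{Agm58} settled the case of general forms with continuous coefficients on smooth domains.

G.~C. Verchota \cite{Ver07} pointed out that these theorems leave open the \emph{coerciveness problem for differential operators}: can a coercive form be chosen for a given $L$? He constructed $pd$ \emph{noncoercive} sums of squares, i.e.\ ones for which no $sos$ representation meets the Aronszajn--Smith condition. In \cite{Ver14} he found fourth order operators in $\R^6$ that have no constant coefficient coercive form on certain nonsmooth convex domains. To our knowledge no such example was known on a smooth domain, or for forms with variable coefficients.

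The first result here is that Hilbert's list is also the complete list for \eqref{question}.

\begin{thm}\label{thm1}
Every elliptic operator of order $2d$ in $\R^n$ has a coercive form on the unit ball if and only if $(n,2d)$ is one of Hilbert's cases. In every other case there is a nonempty open set of elliptic operators that have no semibounded form on any bounded $C^1$ domain. For $n\geq3$ and $d\geq3$ there is a nonempty open set of elliptic operators that have no semibounded form on any Lipschitz domain $\Omega\neq\R^n$.
\end{thm}

An explicit example for the second assertion is the operator in $\R^4$
\[
\partial_w^4+\partial_x^2\partial_y^2+\partial_y^2\partial_z^2+\partial_z^2\partial_x^2-4\partial_w\partial_x\partial_y\partial_z+\tfrac1{400}(\partial_x^4+\partial_y^4+\partial_z^4).
\]
A second order system with no semibounded form is given in the last section.

Among bounded $C^1$ domains the answer to \eqref{question} depends neither on the domain nor on the regularity of the variable coefficients.

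\begin{thm}\label{thm2}
The following are equivalent for an elliptic operator $L$.
\begin{itemize}
\item[(i)] $L$ has a coercive form on some bounded $C^1$ domain.
\item[(ii)] On every bounded $C^1$ domain $L$ has a coercive form with real $C^\infty$ coefficients.
\item[(iii)] For each unit vector $\nu$, some representation matrix for $f$ satisfies Agmon's condition \eqref{agmon} at $\nu$.
\end{itemize}
\end{thm}

Condition (iii) is finite dimensional. For quartics it is reduced to a single inequality in Proposition \ref{quarticprop}. It turns out to hold for all elliptic sums of squares, including the noncoercive ones.

\begin{thm}\label{thm3}
If $f$ is a $pd$ sum of squares, then $L$ has a coercive form on every bounded $C^1$ domain. If also $d\leq3$, one constant coefficient form serves for all these domains.
\end{thm}

The case $d=2$ was announced by Verchota in the last section of \cite{Ver07}. Once corners are admitted, being a sum of squares becomes necessary. Write $x=(x',t)$ and $\Gamma_\epsilon=\{|x'|<\epsilon t\}$. A \emph{truncated cone} is a rotation of some $\Gamma_\epsilon\cap\{|x|<1\}$.

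\begin{thm}\label{thm4}
If $f$ is not a sum of squares, then for all small $\epsilon>0$ the operator $L$ has no semibounded form on the convex domain $\Gamma_\epsilon\cap\{|x|<1\}$.
\end{thm}

By example (ii), only the boundary of $\Sigma_{n,2d}$ remains. Let $\F_k$ be the space of real homogeneous polynomials of degree $k$.

\begin{defn}
A linear functional $\ell$ on $\F_{2d}$ is \emph{positive semi-definite} ($psd$) if $\ell(p^2)\geq0$ for all $p\in\F_d$. Its \emph{null space} is the subspace $\{p\in\F_d:\ell(p^2)=0\}$. A subspace $W\subset\F_d$ is \emph{saturated} if it contains every $q\in\F_d$ such that, for some $N$, $q\F_N$ lies in the ideal generated by $W$.
\end{defn}

The next theorem does for operators what the Aronszajn--Smith theorem does for formally positive forms.

\begin{thm}\label{thm5}
The following are equivalent for an elliptic operator $L$.
\begin{itemize}
\item[(i)] On each bounded Lipschitz domain $L$ has a coercive form with real constant coefficients, which may depend on the domain.
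\item[(ii)] On each truncated cone $L$ has a coercive form with coefficients continuous at the vertex.
\item[(iii)] $\ell(f)>0$ for every nonzero $psd$ functional $\ell$ whose null space is saturated.
\end{itemize}
\end{thm}

Examples \ref{ex1} and \ref{ex2} show that Verchota's noncoercive quartics fail (iii), while his noncoercive sextic satisfies it. The first of these gives a short proof of a nonexistence theorem of the kind in \cite{Ver14}.

The polynomials used below are due to R.~M. Robinson \cite{Rob73}, to M.~D. Choi and T.~Y. Lam \cite{CL77}, and to Choi, Lam and B.~Reznick \cite{CLR87}. Drawing a contradiction from an excess of real zeros is Hilbert's idea, and Lemma \ref{zeros} makes it available when only an integral is known to be nonnegative. The study of $\Sigma_{n,2d}$ through null spaces of $psd$ functionals follows G.~Blekherman \cite{Ble12}. Seeking an obstruction in a nonsmooth convex domain is the idea of \cite{Ver14}.

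\section{A variational setup}

Following \cite{Ver07}, a real symmetric matrix $A=(a_{\alpha\beta})_{|\alpha|=|\beta|=d}$ is called a \emph{representation matrix} for $g\in\F_{2d}$ if $A(\zeta,\zeta)=g(\zeta)$, where $A(z,w)=\sum a_{\alpha\beta}z^\alpha w^\beta$. Put
\[
A[u,v]=\sum a_{\alpha\beta}\partial^\alpha u\,\overline{\partial^\beta v},\qquad A[u]=A[u,u].
\]
The symmetric tensor of $d$th derivatives is denoted $\nabla^du$. On a bounded Lipschitz domain the inequality $\|u\|_{H^{d-1}}\leq\epsilon\|\nabla^du\|_{L^2}+C_\epsilon\|u\|_{L^2}$ shows that terms with $|\alpha|+|\beta|<2d$ do not affect coerciveness, and that it suffices to control $\nabla^du$.

An open cone $\Gamma$ is \emph{tangent} to $\Omega$ at $x_0$ if the characteristic functions of $(\Omega-x_0)/\rho$ tend to that of $\Gamma$ in $L^1_{loc}$ as $\rho\to0$. A Lipschitz domain has a tangent half-space at almost every boundary point. For a bounded $C^1$ domain every half-space $\{x\cdot\nu>0\}$ is tangent somewhere, namely where $x\cdot\nu$ is least.

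\begin{lem}\label{blowup}
Let $\Gamma$ be tangent to $\Omega$ at $x_0$ and let $L$ have a semibounded form on $\Omega$. Then there is a bounded measurable field $A(x)$ of representation matrices for $f$ on $\Gamma$, invariant under dilations, and a $c\geq0$, such that
\begin{equation}\label{cone}
\int_\Gamma A[u]\,dx\geq c\int_\Gamma|\nabla^du|^2dx\qquad\mbox{for all }u\in C_c^\infty(\R^n).
\end{equation}
If the form is coercive one may take $c>0$. If $\Gamma$ is a half-space, or if the coefficients of the form are continuous at $x_0$, one may take $A$ constant.
\end{lem}

\begin{proof}
Let $A_0(x)$ be the real symmetric part of the matrix of top order coefficients, extended by zero off $\Omega$. Test $a[u,v]=\int Lu\,\overline v$ on $u=\phi e^{i\lambda\zeta\cdot x}$, $v=\psi e^{i\lambda\zeta\cdot x}$ and let $\lambda\to\infty$. This shows that $A_0(x)$ represents $f$ almost everywhere in $\Omega$.

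Apply \eqref{coercive} to $\rho^{d-n/2}u((x-x_0)/\rho)$ with $u$ real. The lower order terms are $O(\rho)$. Hence any weak-$*$ limit of $A_0(x_0+\rho x)$ as $\rho\to0$ vanishes off $\Gamma$, represents $f$ on $\Gamma$, and satisfies \eqref{cone} for real $u$, and therefore for complex $u$. The limit is constant on $\Gamma$ when the coefficients are continuous at $x_0$.

The fields on $\Gamma$ that represent $f$, are bounded by $\|A_0\|_\infty$ and satisfy \eqref{cone} with this $c$ thus make up a nonempty weak-$*$ compact convex set. Dilations act on it, and the Markov--Kakutani theorem gives a fixed point. For a half-space apply that theorem first to the tangential translations, and then to the dilations acting on the set of translation invariant fields. A field invariant under both groups is constant.
\end{proof}

For a symmetric bilinear form $M$ on $\F_d$ put $A\cdot M=\sum a_{\alpha\beta}M(\zeta^\alpha,\zeta^\beta)$. A functional $\ell$ on $\F_{2d}$ gives $M_\ell(p,q)=\ell(pq)$, and $A\cdot M_\ell=\ell(g)$ whenever $A$ represents $g$.

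\begin{lem}\label{separate}
Let $\K$ be a compact set of nonzero $psd$ bilinear forms on $\F_d$. Either some representation matrix $A$ for $f$ has $A\cdot M>0$ for all $M\in\K$, or the convex hull of $\K$ contains an $M_\ell$ with $\ell(f)\leq0$. Such an $\ell$ is nonzero and $psd$.
\end{lem}

\begin{proof}
If the convex hull misses the closed convex cone $\{M_\ell:\ell(f)\leq0\}$, some $A$ is positive on $\K$ and nonpositive on that cone. The second property says that $A$ represents $\lambda f$ for some $\lambda\geq0$. Add a small positive multiple of any representation matrix for $f$, and rescale.
\end{proof}

Fix a unit vector $\nu$ and let $\xi$ range over $\nu^\perp$. The \emph{line symbol} of $A$ is
\[
B(\xi;\tau,\sigma)=A(\xi+\tau\nu,\xi+\sigma\nu)=\sum_{j,k=0}^dB_{jk}(\xi)\tau^j\sigma^k .
\]
Every real polynomial that is homogeneous of degree $2d$ in $(\xi,\tau,\sigma)$, symmetric in $\tau,\sigma$, and of degree at most $d$ in each of them, is a line symbol. Indeed each monomial $\xi^\gamma\tau^j\sigma^k$ factors as $(\xi^{\gamma'}\tau^j)(\xi^{\gamma''}\sigma^k)$ with both factors of degree $d$. We say $B$ represents $g$ if $B(\xi;\tau,\tau)=g(\xi+\tau\nu)$. On $H^d(0,\infty)$, with $D=-i\,d/dt$, define
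\[
b_\xi[v,\tilde v]=\int_0^\infty\sum B_{jk}(\xi)D^jv\,\overline{D^k\tilde v}\,dt,\qquad b_\xi[v]=b_\xi[v,v].
\]
For $z,w$ in the upper half-plane
\begin{equation}\label{exp}
b_\xi[e^{izt},e^{iwt}]=\frac{iB(\xi;z,\overline w)}{z-\overline w}.
\end{equation}

Call $B$ \emph{nonnegative} if $b_\xi[v]\geq0$ for all $\xi$ and $v$. By the Fourier transform in the tangential variables, this is \eqref{cone} with $c=0$ on $\{x\cdot\nu>0\}$. When $A$ represents the $pd$ polynomial $f$, \eqref{cone} holds on this half-space with some $c>0$ if and only if \emph{Agmon's condition at $\nu$} holds \cite{Agm58}:
\begin{equation}\label{agmon}
b_\xi[v]>0\mbox{ for }|\xi|=1\mbox{ and every decaying solution }v\neq0\mbox{ of }f(\xi+D\nu)v=0.
\end{equation}
(Each element of $H^d(0,\infty)$ is the $b_\xi$-orthogonal sum of a decaying solution and an element of $H^d_0$, and on $H_0^d$ Plancherel's theorem applies.)

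\section{Real zeros and half-spaces}

Let $\N$ be the set of pairs $(g,\nu)$ for which $g$ is represented by a nonnegative line symbol at $\nu$. Here $g$ need not be $pd$. By Lemma \ref{blowup},
\begin{equation}\label{strategy}
\begin{array}{l}
\mbox{\textit{if $(f,\nu)\notin\N$, then $L$ has no semibounded form on any open set}}\\
\mbox{\textit{to which $\{x\cdot\nu>0\}$ is tangent at some point.}}
\end{array}
\end{equation}

\begin{lem}\label{zeros}
Let the nonnegative line symbol $B$ represent $g\in\F_{2d}$.
\begin{itemize}
\item[(i)] If $g(\xi+\tau\nu)=0$ with $\xi,\tau$ real, then $B(\xi;\tau,\sigma)=0$ for all $\sigma$.
\item[(ii)] If $g(\nu)=0$, then $B$ has degree at most $d-1$ in $\tau$ and in $\sigma$.
\end{itemize}
\end{lem}

\begin{proof}
(i) Let $v_\delta=e^{i(\tau+i\delta)t}$. By symmetry $B(\xi;\tau+i\delta,\tau-i\delta)$ is an even polynomial in $\delta$, and it vanishes at $\delta=0$. By \eqref{exp}, $b_\xi[v_\delta]=O(\delta)$ as $\delta\downarrow0$. The Cauchy--Schwarz inequality gives $b_\xi[v_\delta,e^{iwt}]\to0$, that is $B(\xi;\tau,\overline w)=0$, whenever $\im w>0$.

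(ii) Let $v_\lambda=\lambda^{1-d}e^{-\lambda t}$. Since $B_{dd}=g(\nu)=0$, the even polynomial $B(\xi;i\lambda,-i\lambda)$ has degree at most $2d-2$. Thus $b_\xi[v_\lambda]\to0$ as $\lambda\to\infty$, and so $0=\lim b_\xi[v_\lambda,e^{iwt}]=i^d\sum_kB_{dk}(\xi)\overline w^k$.
\end{proof}

\begin{lem}\label{closed}
\textup{(i)} In each degree $\N$ is closed.

\textup{(ii)} If $(g,\nu)\in\N$ and $E$ is a subspace containing $\nu$, then $(g|_E,\nu)\in\N$.

\textup{(iii)} If $l\in\F_1$ is nonzero and $(l^2g,\nu)\in\N$, then $(g,\nu)\in\N$.
\end{lem}

\begin{proof}
(i) Let $(g_j,\nu_j)\to(g,\nu)$, with nonnegative line symbols $B_j$. After rotations tending to the identity, $\nu_j=\nu$. If the $B_j$ were unbounded, a limit of $B_j/\|B_j\|$ would be a nonzero nonnegative line symbol representing $0$, contrary to Lemma \ref{zeros}(i). So a subsequence converges to a nonnegative line symbol for $g$.

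(ii) Restrict $\xi$ to $E\cap\nu^\perp$.

(iii) Let $B$ be a nonnegative line symbol for $l^2g$. If $l(\nu)\neq0$, Lemma \ref{zeros}(i) and symmetry give $B=l(\xi+\tau\nu)l(\xi+\sigma\nu)B'$ with $B'$ a line symbol for $g$. Then $b'_\xi[l(\xi+D\nu)v]=b_\xi[v]\geq0$. Since $l(\xi+D\nu)$ maps $C_c^\infty([0,\infty))$ onto itself, $B'$ is nonnegative.

If $l(\nu)=0$, Lemma \ref{zeros}(i) gives $B=l(\xi)B''$. Since $l(\xi)b''_\xi[v]\geq0$, the form $b''_\xi$ vanishes where $l(\xi)=0$, and by \eqref{exp} so does $B''$. Hence $B=l(\xi)^2B'$. By Lemma \ref{zeros}(ii), $B'$ is a line symbol for $g$, and it is nonnegative by continuity.
\end{proof}

\section{A positive definite quartic with no coercive form}

Let $d=2$ and normalize $f(\nu)=1$. Two line symbols for $f$ differ by $(\tau-\sigma)^2$ times a quadratic in $\xi$. They are therefore parametrized by $h=B_{20}$, which is an arbitrary homogeneous quadratic on $\nu^\perp$. For $\xi\neq0$ let $\tau_1,\tau_2$ be the roots of $f(\xi+\tau\nu)$ in the upper half-plane.

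\begin{prop}\label{quarticprop}
Agmon's condition holds at $\nu$ if and only if
\begin{equation}\label{window}
|h(\xi)-\re(\tau_1\tau_2)|<|\tau_1-\overline\tau_2|\sqrt{\im\tau_1\im\tau_2}\qquad\mbox{for all }\xi\neq0.
\end{equation}
If $B$ is nonnegative, \eqref{window} holds with $\leq$ in place of $<$.
\end{prop}

\begin{proof}
Fix $\xi$. Put $P(\tau)=(\tau-\tau_1)(\tau-\tau_2)$, $y_j=\im\tau_j$, $\delta=\tau_1-\overline\tau_2$ and $\beta=h-\re(\tau_1\tau_2)$. Then
\[
B=\tfrac12\big(P(\tau)\overline P(\sigma)+\overline P(\tau)P(\sigma)\big)+\beta(\tau-\sigma)^2 .
\]
If $\tau_1\neq\tau_2$, \eqref{exp} shows that the matrix of $b_\xi$ in the basis $e^{i\tau_1t},e^{i\tau_2t}$ has diagonal entries $y_j(|\delta|^2-2\beta)$ and upper corner $i\delta(\beta-2y_1y_2)$. Its determinant is $|\tau_1-\tau_2|^2(y_1y_2|\delta|^2-\beta^2)$. In the coordinates $v(0),Dv(0)$ on the decaying solutions the determinant is therefore $y_1y_2|\delta|^2-\beta^2$, and by continuity this remains true for a double root. At $\beta=0$ the matrix is $psd$. So it is definite exactly when $\beta^2<y_1y_2|\delta|^2$, and indefinite when $\beta^2>y_1y_2|\delta|^2$.
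\end{proof}

For the form $\int\kappa|\Delta u|^2+(1-\kappa)|\nabla^2u|^2$ one has $h=\kappa|\xi|^2$, and \eqref{window} is the classical range $-3<\kappa<1$. Now take the perturbed Choi--Lam quartics of \cite{Ver07}, which are $pd$ for $\eta>0$:
\[
q_\eta=w^4+x^2y^2+y^2z^2+z^2x^2-4wxyz+\eta(x^4+y^4+z^4).
\]

\begin{thm}\label{quarticthm}
If $0<\eta\leq1/400$ and $\nu=(1,0,0,0)$, then $(q_\eta,\nu)\notin\N$.
\end{thm}

\begin{proof}
Suppose $h(x,y,z)$ belongs to a nonnegative line symbol. At the three coordinate vectors $\xi$ the polynomial in $\tau$ is $\tau^4+\eta$, and Proposition \ref{quarticprop} gives $|h+\sqrt\eta|\leq\sqrt{2\eta}$. Hence
\[
\operatorname{trace}h\geq-3(1+\sqrt2)/20>-0.37 .
\]
At the four points $\xi=(\pm1,\pm1,\pm1)$ with $xyz=1$ the polynomial is $\tau^4-4\tau+3+3\eta$. Write $\tau_1=s+iy_1$ and $\tau_2=-s+iy_2$ with $s\geq0$. Comparing coefficients gives
\[
y_1^2=s^2-s^{-1},\qquad y_2^2=s^2+s^{-1},\qquad 4s^4-s^{-2}=3+3\eta .
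\]
Thus $s>1$. The number $m=y_1y_2$ satisfies $3(\eta-m^2)=s^4+2s^{-2}-3\geq0$, so $m\leq1/20$. Proposition \ref{quarticprop} now gives
\[
h(\xi)\leq-s^2-m+\sqrt{m(6s^2+2m)}\leq-s^2+0.56\,s\leq-0.44 .
\]
But the mean of $h$ over these four points is its trace, a contradiction.
\end{proof}

\begin{rem}
No quartic can fail in every direction. Let $c>0$ be the minimum of $f$ on the unit sphere, attained at $\nu$. Then $f-c|\zeta|^4=f_2(\xi)\tau^2+f_3(\xi)\tau+f_4(\xi)\geq0$ at $\zeta=\xi+\tau\nu$. The line symbol $f_2\tau\sigma+\frac12f_3(\tau+\sigma)+f_4+c(|\xi|^2+\tau\sigma)^2$ has a positive definite matrix for $\xi\neq0$, so it satisfies \eqref{agmon}. Hence the hypothesis $d\geq3$ in the last assertion of Theorem \ref{thm1} is necessary.
\end{rem}

\section{A $6$th order example and the proof of Theorem \ref{thm1}}

For $n\geq3$ put $S_k=\sum\zeta_j^k$ and consider the even symmetric sextic (see \cite{CLR87})
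\[
r=\tfrac12(S_2^3-5S_2S_4+6S_6).
\]
For $n=3$ this is Robinson's polynomial
\[
x^6+y^6+z^6-(x^4y^2+x^2y^4+x^4z^2+x^2z^4+y^4z^2+y^2z^4)+3x^2y^2z^2.
\]

\textit{The polynomial $r$ is nonnegative. Its nontrivial real zeros are the vectors with exactly two or exactly three nonzero coordinates, all of the same absolute value.}

To see this put $Y_j=\zeta_j^2$ and minimize $2r=1+\sum(6Y_j^3-5Y_j^2)$ on the simplex $\sum Y_j=1$. If $s=Y_1+Y_2$ and the other coordinates are held fixed, $2r$ is a constant plus $(10-18s)Y_1Y_2$. So at a minimum any two positive coordinates are equal or have sum $5/9$. A pair with sum $5/9$ could be varied freely among minima, and would then violate this alternative with a third positive coordinate. Hence at a minimum the positive coordinates are all equal. If there are $k$ of them, $2r=(k-2)(k-3)/k^2$.

\begin{thm}\label{sexticthm}
$(r,\nu)\notin\N$ for every $\nu$.
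\end{thm}

\begin{proof}
No nonzero cubic vanishes on the zeros of $r$. By invariance under sign changes it suffices to check $\zeta_i\zeta_j\zeta_k$ with distinct indices, which is clear, and $\zeta_i\sum_jc_j\zeta_j^2$. For the latter, the equations $c_i+c_j=0=c_i+c_j+c_k$ force all coefficients to vanish.

Suppose $B$ is a nonnegative line symbol for $r$. The coefficient of $\sigma^3$ in $B$ is a cubic in $\zeta=\xi+\tau\nu$ with value $r(\nu)$ at $\nu$. It vanishes on the zeros of $r$ by Lemma \ref{zeros}(i). So it is identically zero, and $r(\nu)=0$. By Lemma \ref{closed}(ii) and symmetry we may take $n=3$ and, rescaling $\tau$ and $\sigma$, $\nu=(1,1,1)$ or $\nu=(1,1,0)$.

Now $B$ has degree at most $2$ in $\tau$ and in $\sigma$. The coefficient of $\sigma^2$,
\[
G=B_{22}(\xi)\tau^2+B_{12}(\xi)\tau+B_{02}(\xi),
\]
is a quartic in $\zeta$ that vanishes on the zeros of $r$. Here $B_{22}$ and $2B_{12}$ are the coefficients of $\tau^4$ and $\tau^3$ in $r(\xi+\tau\nu)$.

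Let $\nu=(1,1,1)$. After averaging $B$ over permutations of the coordinates,
\[
G=c_1e_1^4+c_2e_1^2e_2+c_3e_1e_3+c_4e_2^2
\]
in the elementary symmetric polynomials. The zeros $(1,-1,0)$, $(1,1,0)$, $(1,1,-1)$ and $(1,1,1)$ give in turn $c_4=0$, $c_2=-4c_1$, $c_3=5c_1$ and $-12c_1=0$. So $G=0$. But $B_{22}\neq0$, because $r(\tau+1,\tau+1,\tau-2)=9(\tau-2)^2(2\tau-1)^2$.

Let $\nu=(1,1,0)$ and write $\zeta=(\tau+s,\tau-s,z)$. Then $r$ is even in $\tau$ with leading term $(32s^2+z^2)\tau^4$. So $G=(32s^2+z^2)\tau^2+h(s,z)$ with $h$ a binary quartic. The zeros $(\tau,s,z)=(1,0,1)$, $(0,1,0)$, $(0,1,\pm1)$, $(1,1,\pm2)$ give
\[
h(0,1)=-1,\qquad h(1,0)=h(1,\pm1)=0,\qquad h(1,\pm2)=-36 .
\]
The fourth difference of $h(1,z)$ over $z=-2,\ldots,2$ is therefore $-72$, while it must equal $24h(0,1)=-24$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm1}]
Hilbert's cases are example (iii) of the Introduction.

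Let $n\geq3$, $d\geq3$ and $f_0=\zeta_1^{2d-6}r$. By Theorem \ref{sexticthm} and Lemma \ref{closed}(iii), $(f_0,\nu)\notin\N$ for every $\nu$. Since $\N$ is closed and the sphere is compact, the same holds for all $f$ in a neighborhood of $f_0$. That neighborhood contains the $pd$ polynomials $f_0+\eta|\zeta|^{2d}$ with $\eta>0$ small. Now apply \eqref{strategy}.

Let $n\geq4$ and $d=2$. By Theorem \ref{quarticthm} and Lemma \ref{closed}(i),(ii), all $f$ near $q_{1/400}+\zeta_5^4+\cdots+\zeta_n^4$ are $pd$ and have $(f,\nu)\notin\N$ for $\nu=(1,0,\ldots,0)$. Again \eqref{strategy} applies.
\end{proof}

\section{Proofs of Theorems \ref{thm2} and \ref{thm3}}

A $C^1$ change of variables does not preserve $H^d$, so a substitute for flattening the boundary is needed.

\begin{lem}\label{flat}
Let a constant $A$ satisfy \eqref{cone} on $\{t>0\}$ with $c>0$. If $\phi$ has Lipschitz constant $\epsilon\leq1$ and $\Omega=\{t>\phi(x')\}$, then for $u\in H^d(\Omega)$
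\[
\int_\Omega A[u]\,dx\geq c\|\nabla^du\|_{L^2(\Omega)}^2-C\epsilon\|u\|_{H^d(\Omega)}^2,
\]
with $C$ independent of $\phi$.
\end{lem}

\begin{proof}
Extend $u$ to $\R^n$ with $\|u\|_{H^d(\R^n)}\leq C\|u\|_{H^d(\Omega)}$ \cite[Ch.~VI]{Ste70}. Compose $\nabla^{d-1}u$ and $\nabla^du$ with the measure preserving map $(x',t)\mapsto(x',t+\phi(x'))$. This gives symmetric tensor fields $V$ and $T$ on $\R^n$ with $|\nabla V-T|\leq\epsilon|T|$.

If $X$ is a symmetric tensor of rank $d-1$ and $\zeta\in\R^n\setminus\{0\}$, then $\zeta\otimes X$ is symmetric only when it lies in $\C\zeta^{\otimes d}$. So its distance to $\C\zeta^{\otimes d}$ is at most $C$ times its distance to the symmetric tensors. By rotation invariance $C$ is independent of $\zeta$.

Let $\widehat{T_0}(\zeta)$ be the orthogonal projection of $\widehat T(\zeta)$ on $\C\zeta^{\otimes d}$. Taking $X=\widehat V(\zeta)$ gives $\|T-T_0\|_{L^2}\leq C\epsilon\|T\|_{L^2}$. The field $T_0$ lies in the $L^2$ closure of $\nabla^dC_c^\infty(\R^n)$, so it satisfies the half-space inequality. Hence $T$ satisfies it with an error of at most $C\epsilon\|T\|_{L^2(\R^n)}^2$.
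\end{proof}

\begin{proof}[Proof of Theorem \ref{thm2}]
Lemma \ref{blowup} gives (i)$\Rightarrow$(iii), and (ii)$\Rightarrow$(i) is trivial.

Assume (iii) and let $\Omega$ be a bounded $C^1$ domain. Use Lemma \ref{flat} at boundary points and Plancherel's theorem at interior points. This covers $\overline\Omega$ by finitely many open sets $U_j$, each with a representation matrix $A_j$ for $f$ such that $\int_\Omega A_j[u]$ is coercive over $C_c^\infty(U_j)$. Choose real $\phi_j\in C_c^\infty(U_j)$ with $\sum\phi_j^2=1$ near $\overline\Omega$. Then
\begin{equation}\label{patch}
\sum_j\int_\Omega A_j[\phi_ju,\phi_jv]\,dx
\end{equation}
is coercive. It is a form for $\sum\phi_jL\phi_j$, which differs from $L$ on $\Omega$ by an operator of order less than $2d$ with real smooth coefficients. Subtracting terms with $|\alpha|+|\beta|<2d$ removes the difference and preserves coerciveness.
\end{proof}

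If a single $A$ satisfies \eqref{agmon} at every $\nu$, all $A_j$ can be taken equal to $A$. Then \eqref{patch} differs from $\int_\Omega A[u,v]$ by lower order terms, so the latter is coercive.

\begin{proof}[Proof of Theorem \ref{thm3}]
Let $f=\sum p_j^2$ and fix $\nu$. For $\xi$ and $v$ as in \eqref{agmon} put
\[
M_{\xi,v}(p,q)=\re\int_0^\infty p(\xi+D\nu)v\;\overline{q(\xi+D\nu)v}\,dt,\qquad p,q\in\F_d,
\]
so that $A\cdot M_{\xi,v}=b_\xi[v]$. With the normalization $\sum_{k<d}|D^kv(0)|^2=1$ these make up a compact set $\K_\nu$ of nonzero $psd$ forms, because the roots of $f(\xi+\tau\nu)$ vary continuously and are never real.

Suppose no representation matrix for $f$ satisfies \eqref{agmon} at $\nu$. By Lemma \ref{separate}, after rescaling the solutions, there is a finite sum $M_\ell=\sum_mM_{\xi_m,v_m}\neq0$ with $\ell(f)\leq0$. The null space $W$ of $\ell$ consists of the $p$ with $p(\xi_m+D\nu)v_m=0$ for all $m$, and it contains every $p_j$. Writing $p'=\nu\cdot\nabla p$, we claim that
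\begin{equation}\label{derive}
p\in W\mbox{ and }l\in\F_1\quad\mbox{imply}\quad lp'\in W .
\end{equation}

Abbreviate $p(\xi+\tau\nu)$ to $p(\tau)$ and consider the Bezoutian
\[
E(\xi;\tau,\sigma)=\frac{p(\tau)p'(\sigma)-p'(\tau)p(\sigma)}{\tau-\sigma}=\sum_{j,k<d}E_{jk}(\xi)\tau^j\sigma^k .
\]
Then $B=l(\tau)l(\sigma)E$ is a line symbol representing $l^2(p'^2-pp'')$. Fix $m$, let $\xi=\xi_m$ and put $y=l(D)v_m$. The integrand of $b_\xi[v_m]$ is $\sum E_{jk}D^jy\,\overline{D^ky}$. Its derivative in $t$ is
\[
i\big(p(D)y\,\overline{p'(D)y}-p'(D)y\,\overline{p(D)y}\big)=0 .
\]
The integrand tends to $0$ at infinity, so it vanishes identically. Summing over $m$ gives $\ell(l^2p'^2-l^2pp'')=0$. Since $p\in W$ and $l^2p''\in\F_d$, also $\ell(l^2pp'')=0$. Thus $\ell((lp')^2)=0$, which is \eqref{derive}.

For $h\in\F_k$ one has $lhp^{(k+1)}=l(hp^{(k)})'-lh'p^{(k)}$. So \eqref{derive} gives by induction $p^{(k)}\F_k\subset W$ for $p\in W$ and $k\leq d$. Some $p_j$ has $p_j^{(d)}=d!\,p_j(\nu)\neq0$. Hence $W=\F_d$ and $\ell=0$, a contradiction. Theorem \ref{thm2} now gives the first assertion.

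Let $d\leq3$. The case $d=1$ is one of Hilbert's cases, so assume $d\geq2$. If no single $A$ satisfies \eqref{agmon} at every $\nu$, apply Lemma \ref{separate} to the compact set $\bigcup_\nu\K_\nu$. This gives a sum $M_\ell$ as before, with normals $\nu_m$ depending on $m$. Each $v_m$ is annihilated by the greatest common divisor of the real polynomials $p_j(\xi_m+\tau\nu_m)$. That divisor has degree at most $3$ and no real root, so it is quadratic. Hence $v_m$ is a multiple of a single exponential $e^{i\tau_mt}$. The matrix $\Delta$ defined by
\[
\Delta(z,w)=\big((z\cdot w)^2-(z\cdot z)(w\cdot w)\big)(z\cdot w)^{d-2}
\]
represents $0$, and $\Delta(z,\overline z)>0$ for $z=\xi_m+\tau_m\nu_m$. By \eqref{exp}, $0=\Delta\cdot M_\ell>0$, a contradiction.
\end{proof}

\begin{rem}
Condition (iii) of Theorem \ref{thm2} is open in $f$. Outside Hilbert's cases the boundary of $\Sigma_{n,2d}$ contains $pd$ polynomials. So by Theorem \ref{thm3} some elliptic operators that are not sums of squares also have coercive forms on all bounded $C^1$ domains.
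\end{rem}

\section{Proof of Theorem \ref{thm4}}

Suppose $L$ has semibounded forms for a sequence $\epsilon\to0$. It must be shown that $f$ is an $sos$. Let $A_\epsilon(x)$ be the dilation invariant fields on $\Gamma_\epsilon$ given by Lemma \ref{blowup}. No uniform bound for them is available. Put $c_\epsilon=\int_{\Gamma_\epsilon}e^{-2t}dx$ and
\[
\langle u,v\rangle_\epsilon=c_\epsilon^{-1}\int_{\Gamma_\epsilon}A_\epsilon[u,v]\,dx .
\]
This is a continuous $psd$ Hermitian form on $H^d(\Gamma_\epsilon)$, with seminorm $\|\cdot\|_\epsilon$. Let $\nu=(0,\ldots,0,1)$ and $e_z(x)=e^{iz\cdot x}$. For real $\zeta$,
\[
P_\epsilon(\zeta)=\|e_{\zeta+i\nu}\|_\epsilon^2=c_\epsilon^{-1}\int_{\Gamma_\epsilon}A_\epsilon(x)(\zeta+i\nu,\zeta-i\nu)\,e^{-2t}dx
\]
is a polynomial of degree $2d$ with leading part $f$. Define $m_\epsilon>0$ by
\[
m_\epsilon^2=\sup_\zeta\,(1+|\zeta|)^{-2d}P_\epsilon(\zeta).
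\]
These numbers are bounded away from zero.

By dilation invariance $\|e_{\zeta+i\delta\nu}\|_\epsilon=\delta^{d-n/2}P_\epsilon(\zeta/\delta)^{1/2}$ for $\delta>0$. Fourier inversion and Minkowski's inequality therefore give, for Schwartz functions $\psi$,
\begin{equation}\label{wiener}
\|e^{-\delta t}\psi\|_\epsilon\leq C_\delta\,m_\epsilon\int(1+|\zeta|)^d|\widehat\psi(\zeta)|\,d\zeta .
\end{equation}
Fix a smooth $\chi$ with all derivatives bounded, equal to $1$ on $\Gamma_1$ and supported within distance $1$ of $\Gamma_1$.\medskip

\noindent1. \textit{A limiting kernel.} Let $z$ range over a compact subset of $U=\{z\in\C^n:\im z_n>0\}$. Choose $\delta,\epsilon_0>0$ with $\im z_n\geq3\delta$ and $\epsilon_0|\im z'|\leq\delta$ there. The functions $\chi(x'/\epsilon_0,t)e^{\delta t}e_z$ are then bounded in the Schwartz space. So \eqref{wiener} gives $\|e_z\|_\epsilon\leq Cm_\epsilon$ for $\epsilon\leq\epsilon_0$. By Montel's theorem, along a subsequence
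\[
m_\epsilon^{-2}\langle e_z,e_w\rangle_\epsilon\longrightarrow K(z,w)
\]
locally uniformly on $U\times U$. The kernel $K$ is $psd$ and holomorphic in $(z,\overline w)$. The polynomials $P_\epsilon/m_\epsilon^2$ have norm one in a finite dimensional space, so their limit $P(\zeta)=K(\zeta+i\nu,\zeta+i\nu)$ is a nonzero polynomial.\medskip

\noindent2. \textit{The $m_\epsilon$ are bounded along this subsequence.} For real $\eta$ with $\eta_n>0$, the integrand $A_\epsilon[e_{i\eta}]=f(\eta)e^{-2\eta\cdot x}$ does not depend on the choice of $A_\epsilon$. Hence $\|e_{i\eta}\|_\epsilon^2\to f(\eta)\eta_n^{-n}$. If the $m_\epsilon$ were unbounded, then $K(i\eta,i\eta)=0$, and so $K(i\eta,w)=0$, for all such $\eta$ and all $w\in U$. By the identity theorem $K=0$, contradicting $P\neq0$. It follows that the leading part of $P$ is a positive multiple of $f$.\medskip

\noindent3. \textit{For each real $\tau$, $P(\zeta',\tau)$ is an $sos$ in $\zeta'$.} At $z=(0,\tau+i)$ the derivative $\partial_{z'}^\mu e_z$ agrees on $\Gamma_\epsilon$ with $\epsilon^{|\mu|}e^{-t/2}\psi_\mu(x'/\epsilon,t)$, where
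\[
\psi_\mu(x)=\chi(x)\,(ix')^\mu e^{i\tau t-t/2}
\]
is a fixed Schwartz function. By \eqref{wiener} its seminorm is $O(\epsilon^{|\mu|-d})$. The Taylor coefficients of the entire function
\[
K\big((z',\tau+i),(w',\tau+i)\big)=\sum G_{\mu\kappa}\,z'^\mu\,\overline{w'}^{\,\kappa}
\]
therefore make up a $psd$ Hermitian matrix with $G_{\mu\mu}=0$ for $|\mu|>d$. The corresponding rows and columns vanish. Hence $P(\zeta',\tau)=\sum_{|\mu|,|\kappa|\leq d}(\re G_{\mu\kappa})\,\zeta'^{\mu+\kappa}$ is an $sos$.\medskip

As $\tau\to\infty$, $\tau^{-2d}P(\tau\zeta',\tau)$ tends to a positive multiple of $f(\zeta',1)$. The cone of sums of squares of polynomials of degree at most $d$ is closed \cite{Rob73}. So $f(\zeta',1)$ belongs to it, and homogenizing shows that $f$ is an $sos$.\qed

\section{Proof of Theorem \ref{thm5}}

The implication (i)$\Rightarrow$(ii) is trivial.

\begin{proof}[Proof that \textup{(iii)} implies \textup{(i)}]
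Let $\Omega$ be a bounded Lipschitz domain. We use the inequality of J.~Ne\v cas \cite{Nec66}: for each $N$ and all $v\in L^2(\Omega)$,
\begin{equation}\label{necas}
\|v\|_{L^2(\Omega)}\leq C\Big(\sum_{|\gamma|=N}\|\partial^\gamma v\|_{H^{-N}(\Omega)}+\|v\|_{H^{-1}(\Omega)}\Big).
\end{equation}

Let $\K$ be the set of all limits
\[
M(p,q)=\lim_j\int_\Omega p(\partial)u_j\;q(\partial)u_j\,dx,\qquad p,q\in\F_d,
\]
along sequences of real $u_j\in H^d(\Omega)$ with $\|\nabla^du_j\|_{L^2}=1$ and $\|u_j\|_{L^2}\to0$. Such sequences tend to $0$ in $H^{d-1}(\Omega)$. By a diagonal argument $\K$ is compact, and it consists of nonzero $psd$ forms.

The null space $W$ of each $M\in\K$ is saturated. For suppose that every $\zeta^\gamma q$ with $|\gamma|=N$ is a sum of products $hp$ with $h\in\F_N$ and $p\in W$. Since $p(\partial)u_j\to0$ in $L^2$, the right side of \eqref{necas} tends to $0$ for $v=q(\partial)u_j$. Thus $q\in W$.

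Intersections of saturated subspaces are saturated, so every member of the convex hull of $\K$ has a saturated null space. By (iii) and Lemma \ref{separate}, some representation matrix $A$ for $f$ is positive on $\K$. If $\int_\Omega A[u]$ were not coercive, there would be real $u_j$ with $\|\nabla^du_j\|_{L^2}=1$ and $\int_\Omega A[u_j]<j^{-1}-j\|u_j\|_{L^2}^2$. A subsequence would then yield $M\in\K$ with $A\cdot M\leq0$.
\end{proof}

For the remaining implication let $W\subset\F_d$ be saturated and let $V\subset\F_d^*$ be its annihilator. Let $Ju(x)$ denote the functional $p\mapsto p(\partial)u(x)$ on $\F_d$. Call $u$ a \emph{solution} if $p(\partial)u=0$ for all $p\in W$, that is, if $Ju$ takes its values in $V_\C=V\otimes\C$.

\begin{lem}\label{jets}
There is a unit vector $\nu\in\R^n$ with the following property. For each $T\in V$ there is a real solution $u$ with $Ju(t\nu)=e^{-t}T$ for all $t$, and $u$ is a finite sum of terms $h(x)e^{z\cdot x}$ with $h$ a polynomial and $z\cdot\nu=-1$.
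\end{lem}

\begin{proof}
First we show that the values $Ju(0)$ of the solutions $u=he^{z\cdot x}$ with $z\in\C^n\setminus\{0\}$ span $V_\C$. Let $q\in\F_d\otimes\C$ be annihilated by all of them. Let $I\subset\C[\zeta]$ be the ideal generated by $W$, and $\mathfrak m_z$ the maximal ideal at $z\neq0$. A linear functional on $\C[\zeta]$ that vanishes on $\mathfrak m_z^k$ has the shape $p\mapsto p(\partial)(he^{z\cdot x})(0)$. If it also vanishes on $I$, then $he^{z\cdot x}$ is a solution. Hence $q\in I+\mathfrak m_z^k$ for every $k$.

By Krull's intersection theorem $sq\in I$ for some $s$ with $s(z)\neq0$. So the ideal $\{s:sq\in I\}$ has no zero off the origin. By the Nullstellensatz it contains $\F_N$ for some $N$. Since $W$ is saturated, the real and imaginary parts of $q$ lie in $W$. This proves the spanning.

Choose finitely many solutions $h_je^{z_j\cdot x}$ whose values $Ju(0)$ span $V_\C$, and a real unit vector $\nu$ with all $z_j\cdot\nu\neq0$. A complex dilation $u(x)\mapsto u(\lambda x)$ preserves solutions and multiplies $Ju(0)$ by $\lambda^d$. So we may assume that $z_j\cdot\nu=-1$ for all $j$.

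Let $\mathcal U$ be the space of solutions that are finite sums of terms $he^{z\cdot x}$ with $z\cdot\nu=-1$. Let $\mathcal P$ be the space of the $V_\C$-valued polynomials $e^tJu(t\nu)$, $u\in\mathcal U$. Their values at $t=0$ fill $V_\C$.

The operators $\nu\cdot\partial$ and $x\cdot\partial$ preserve $\mathcal U$. They act on $\mathcal P$ as $\frac d{dt}-1$ and $t(\frac d{dt}-1)+d$. Hence $\frac d{dt}$ preserves $\mathcal P$. So does $(\frac d{dt}-1)^{-1}=-\sum_k(\frac d{dt})^k$, and therefore so does multiplication by $t$. Consequently, for each $Q\in\mathcal P$ the constant polynomial
\[
Q(0)=\sum_k\frac{(-t)^k}{k!}Q^{(k)}(t)
\]
is in $\mathcal P$. Thus $V\subset\mathcal P$, and it remains only to take real parts.
\end{proof}

\begin{proof}[Proof that \textup{(ii)} implies \textup{(iii)}]
Let $\ell\neq0$ be $psd$ with saturated null space $W$. Then $M_\ell=\sum_{j=1}^mT_j\otimes T_j$ for some basis $T_1,\ldots,T_m$ of $V$. Let $u_1,\ldots,u_m$ be the corresponding solutions from Lemma \ref{jets}, and rotate so that $\nu$ is the axis of $\Gamma_\epsilon$. For small $\epsilon$ all derivatives of the $u_j$ are $O(e^{-t/2})$ in $\Gamma_\epsilon$. For a real symmetric $m\times m$ matrix $S$ put
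\[
\Phi_\epsilon(S)=c_\epsilon^{-1}\int_{\Gamma_\epsilon}\sum_{j,k}S_{jk}\,Ju_j\otimes Ju_k\,dx,\qquad c_\epsilon=\int_{\Gamma_\epsilon}e^{-2t}dx .
\]

Because the $u_j$ are solutions, the linear map $\Phi_\epsilon$ takes its values in the symmetric square of $V$. Substitute $\epsilon x'$ for $x'$ and use dominated convergence. As $\epsilon\to0$, $\Phi_\epsilon$ tends to $S\mapsto\sum S_{jk}T_j\otimes T_k$, which is an isomorphism onto that symmetric square. So for small $\epsilon$ one has $M_\ell=\Phi_\epsilon(S)$ with $S$ near the identity, hence positive definite. Factoring $S$ gives real linear combinations $w_1,\ldots,w_m$ of the $u_j$ with
\[
\sum_j\int_{\Gamma_\epsilon}Jw_j\otimes Jw_j\,dx=M_\ell .
\]
By (ii) and Lemma \ref{blowup}, a constant representation matrix $A$ for $f$ satisfies \eqref{cone} on $\Gamma_\epsilon$ with $c>0$. By cutting off, the inequality extends to the $w_j$. Therefore
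\[
\ell(f)=A\cdot M_\ell=\sum_j\int_{\Gamma_\epsilon}A[w_j]\,dx>0.\qedhere
\]
\end{proof}

\begin{example}\label{ex1}
The noncoercive quartics of \cite[Theorem 4.1]{Ver07} are, for $0<\gamma<1/3$,
\[
f=(u^2+v^2+vw)^2+(w^2-\gamma(x^2+y^2+z^2))^2+(wx-yz)^2+(wy-zx)^2+(wz-xy)^2 .
\]
Let $W$ be the span of the five quadratics and $W_0$ the span of the last four. In the proof of \cite[Theorem 3.4]{Ver07} it is shown that $W_0$ has no nontrivial zero in $\C^4$, and that no nonzero matrix representing $0$ is semi-definite on the annihilator of $W_0$. By separation there is a $psd$ functional $\ell_0$ in the variables $w,x,y,z$ with null space exactly $W_0$. Define
\[
\ell(g)=\int_0^{2\pi}\ell_0\Big(g\big(\tfrac w2\cos\theta,\tfrac w2(\sin\theta-1),w,x,y,z\big)\Big)\,d\theta .
\]
The substitution annihilates $u^2+v^2+vw$. A quadratic is in the null space of the $psd$ functional $\ell$ exactly when all Fourier coefficients of its image lie in $W_0$. The nonconstant coefficients are multiples of $w$, and $W_0$ contains no nonzero multiple of $w$. It follows that the null space of $\ell$ is $W$.

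The five quadratics and $v$ have no common nontrivial complex zero, so they are a regular sequence. Hence $v$ is not a zero divisor modulo the quadratics, and $W$ is saturated. Since $\ell(f)=0$, condition (iii) fails. So on some truncated cone in $\R^6$ there is no coercive form with continuous coefficients.
\end{example}

\begin{example}\label{ex2}
The noncoercive sextic of \cite[Theorem 5.2]{Ver07} is $f=(wq_1)^2+(xq_1)^2+(yq_2)^2+(zq_3)^2$, where $\rho=w^2+x^2$ and
\[
q_1=\rho-y^2-\tfrac12z^2,\qquad q_2=y^2-z^2-\tfrac12\rho,\qquad q_3=z^2-\rho-\tfrac12y^2 .
\]
Let $\ell$ be $psd$ with saturated null space $W$ and $\ell(f)\leq0$. Then $W$ contains the four cubics. Since $w,x,yq_2,zq_3$ have no common nontrivial zero, saturation gives $yq_1,zq_1\in W$. Hence $y(2y^2-5z^2)$ and $z(z^2-3y^2)$ are in $W$, and so
\[
2\ell(y^4z^2)=5\ell(y^2z^4)=15\ell(y^4z^2).
\]
Thus $y^2z,yz^2\in W$, and then $y^3,z^3,y\rho,z\rho\in W$. Next $\ell(\rho^3)=\ell(\rho^2q_1)=0$, so $w^3,x^3\in W$. Saturation now gives $W=\F_3$ and $\ell=0$. So (iii) holds. On each bounded Lipschitz domain this operator has a constant coefficient coercive form, although none of its $sos$ representations supplies one.
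\end{example}

\section{Final remarks on systems and on the remaining cases}

For systems the obstruction of Theorem \ref{thm1} appears already at second order. Forms are defined as before, with matrix coefficients. Indices are taken modulo $3$.

\begin{thm}
For all small $\eta>0$ the symmetric $3\times3$ system in $\R^3$
\[
(Lu)_j=-(4+\eta)\Delta u_j+3\,\partial_j\operatorname{div}u+3\,\partial_{j+2}^2u_j
\]
satisfies the strict Legendre--Hadamard condition and has no semibounded form on any Lipschitz domain $\Omega\neq\R^3$.
\end{thm}

\begin{proof}
The symbol is $F+\eta|\zeta|^2|a|^2$, where
\[
F(\zeta,a)=\sum_j(4\zeta_j^2+4\zeta_{j+1}^2+\zeta_{j+2}^2)a_j^2-3(\zeta\cdot a)^2 .
\]
By \cite{CKL92}, $\sum_j(\alpha\zeta_j^2+\beta\zeta_{j+1}^2+\gamma\zeta_{j+2}^2)a_j^2\geq(\zeta\cdot a)^2$ for nonnegative parameters with $1\leq\alpha\leq2$, $\alpha+\beta+\gamma\geq3$ and $\beta\gamma\geq(2-\alpha)^2$. Taking $(\alpha,\beta,\gamma)=(\frac43,\frac43,\frac13)$ gives $F\geq0$.

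A representation matrix for $F$ is now a symmetric bilinear form $A$ on $\R^3\otimes\R^3$ with $A(\zeta\otimes a,\zeta\otimes a)=F(\zeta,a)$. Its line symbol is $A((\xi+\tau\nu)\otimes a,(\xi+\sigma\nu)\otimes a')$. Apply the proof of Lemma \ref{zeros}(i) to $ae^{i(\tau+i\delta)t}$ and $a'e^{iwt}$, with $a,a'$ real. It shows that a nonnegative line symbol vanishes for all $\sigma,a'$ at each real zero $(\xi+\tau\nu,a)$ of the polynomial it represents. The proofs of Lemmas \ref{blowup} and \ref{closed}(i) then apply without change. So it suffices to show that $F$ has no nonnegative line symbol at any $\nu$.

If it had one, then $A(\zeta\otimes a,\nu\otimes a')=0$ for all $a'$ and all real zeros $(\zeta,a)$ of $F$. Among the zeros are $\zeta=(\sqrt2,\pm1,0)$, $a=(1,\pm\sqrt2,0)$ and their cyclic permutations. In terms of the matrix units $E_{jk}$, the span of these $\zeta\otimes a$ contains $E_{jj}+E_{j+1,j+1}$ and $2E_{j,j+1}+E_{j+1,j}$ for each $j$. The zeros $\zeta=a=(1,\pm1,\pm1)$ add $E_{j,j+1}+E_{j+1,j}$. So the $\zeta\otimes a$ span $\R^3\otimes\R^3$, and $F(\nu,a')=0$ for all $a'$. But the quadratic form $F(\nu,\cdot)$ has trace $6$.
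\end{proof}

It has been known since Terpstra \cite{Ter39} that a strictly rank-one convex quadratic energy cannot always be made convex by adding a null Lagrangian. The theorem shows that it cannot always be made even quasiconvex at the boundary, in the sense of \cite{BM84}, for a single normal direction.

Three finer questions are not decided here. The first is whether constant coefficients suffice in Theorem \ref{thm3} when $d\geq4$. The second is whether some fourth order operator lacks a coercive form on every bounded Lipschitz domain. The third is whether measurable coefficients enlarge the class of operators in Theorem \ref{thm5}. By Theorem \ref{thm4} they can add only operators whose symbols lie on the boundary of $\Sigma_{n,2d}$.

\end{document}
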